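\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Kr}{\mathsf{K}}
\newcommand{\hilb}{\mathcal{H}\textnormal{ilb}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ann}{ann}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defin}[lemma]{Definition}

\begin{document}

\title{A sharp rationality criterion for components\\ of Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
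The value $h_3$ of the Hilbert function of a local algebra $(A,\m)$ is the minimal number of generators of $\m^3$. We prove that a component of a Hilbert scheme of points in $\PP^n$ is rational if its general member has $h_3\leq 2$ at every point. There is no restriction on length, embedding dimension or socle degree, and no smoothness assumption. The bound is sharp: every variety over $\overline{\mathbb Q}$ is stably birational to a generically smooth component whose general member has Hilbert function $(1,n,2n+6,3)$ for some $n$.
\end{abstract}

\section{Introduction}

This paper locates the passage from rational to irrational components of the Hilbert scheme $\hilb^n_d$ of $d$ points in $\PP^n$, in terms of the algebras that the components parameterize. Our starting point is the work of Lella and Roggero \cite{LR}. Using Gr\"obner strata, they proved that a component of a Hilbert scheme is rational if it is smooth, or if it contains a smooth point given by a segment ideal. For points, these hypotheses are hard to check away from the smoothable component. The other components that have been described explicitly were seen to be rational from their construction.

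Some hypothesis is necessary. Farkas, Pandharipande and Sammartano \cite{FPS}, using Jelisiejew's frames \cite{Jpath}, found irrational components for $n\geq 12$ (see also \cite{Wu}). Their algebras have very large socle degree, and they ask whether these components are reduced.

\medskip

Our main result is a criterion that involves only one value of the Hilbert function $h_i=\dim \m^i/\m^{i+1}$ (see Theorem \ref{th:rational}).

\begin{thA}
Let $H$ be an irreducible component of $\hilb^n_d$. If every local ring of the general member of $H$ has $h_3\leq 2$, then $H$ is rational.
\end{thA}

The component may be generically non-reduced, and the statement then concerns its support. The locus of algebras with a given Hilbert function can be reducible already for $(1,n,3,2)$, see \cite{GKS}, and we do not decide which of its pieces are components. We show instead that every piece which could be a component is rational.

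The first step is a bound on the socle degree (see Theorem \ref{th:socle}).

\begin{thB}
If the general algebra of an elementary component has $h_3\leq 2$, then $\m^6=0$. If moreover $\m^5\neq0$, its inverse system is generated by polynomials of degree at most two and by two polynomials with leading forms $x^5$ and $x^3y$.
\end{thB}

The proof extends the ray families of Casnati, Jelisiejew and Notari \cite{CJN}. They detach a point along a line, and we detach it along a plane curve with a double point. For $h_3=1$ lines are enough, as shown by Ga\l\k{a}zka, Keneshlou and \v{S}ivic \cite{GKS}.

The algebras that remain are governed by a pencil of cubic forms. The linear relations among their derivatives define a Kronecker module, with eigenvalues in $\PP^1$. A cubic monomial involves at most three eigenvalues, and three points of $\PP^1$ have no moduli. This is the reason behind Theorem A.

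For $h_3=3$ the points of $\PP^1$ can be replaced by lines of $\PP^2$, and a cubic monomial detects whether three lines are concurrent. Rationality then fails in the strongest possible way (see Theorem \ref{th:universal}).

\begin{thC}
For every irreducible variety $Y$ defined over $\overline{\mathbb Q}$ there are an integer $n$ and a generically smooth elementary component $H$ of $\hilb^n_{3n+10}$ such that:
\begin{enumerate}[i)]
\item the general member of $H$ has Hilbert function $(1,n,2n+6,3)$;
\item $H$ is stably birational to $Y$.
\end{enumerate}
\end{thC}

Every component is defined over $\overline{\mathbb Q}$. So the components with $h_3=3$ already account for all stable birational types that can occur, and for all the MRC quotients asked about in \cite{FPS}. Here $n$ depends on $Y$, and we prove no such statement for a fixed $n$.

The use of Mn\"ev's theorem to produce pathologies follows Vakil \cite{V}. His results were carried to Hilbert function strata by Erman \cite{E} and, up to retraction, to Hilbert schemes of points by Jelisiejew \cite{Jpath}. Recognizing a component from its tangent vectors of negative degree goes back to Iarrobino and Emsalem \cite{IE} and Shafarevich \cite{Sh}; see also \cite{Jel}.

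\medskip

We fix notation in \S\ \ref{sec:notation} and prove Theorem B in \S\ \ref{sec:socle}. In \S\ \ref{sec:kronecker} we show that certain strata of Kronecker modules are rational, and in \S\ \ref{sec:rational} we deduce Theorem A. Theorem C is proved in \S\ \ref{sec:lines}.

\section{Notation}\label{sec:notation}

\begin{enumerate}
\item The field $k$ is algebraically closed of characteristic zero. Components carry their reduced structure. A component is \emph{generically smooth} if the Hilbert scheme is smooth at its general point.

\item $V$ is a vector space of dimension $n$ and $X=V^*$. The power series ring $S=k[[V]]$ acts by differentiation, written $\circ$, on $P=\bigoplus_i S^iX$. We write $\m$ for the maximal ideal of $S$ and of its quotients.

\item A finite algebra $A=S/I$ is determined by its \emph{inverse system} $M=I^\perp\subset P$. Let $M_{\leq i}$ consist of the elements of degree at most $i$. Then $M/M_{\leq i-1}$ is dual to $\m^i\subset A$, and the leading forms of degree $i$ of elements of $M$ span a space of dimension $h_i$. If $h_1=n$, then $M_{\leq2}=P_{\leq1}\oplus Q$ with $Q\subset S^2X$. The \emph{socle degree} is the largest $s$ with $\m^s\neq0$ in $A$.

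\item A tuple of polynomials is an element $f\in P\otimes U$, with $U$ an auxiliary vector space. For $m\in U^*$ and $v\in V$ we write $m\circ f\in P$ for the contraction, and we set $(v\otimes m)\circ f=v\circ(m\circ f)$. For a subspace $R\subset V\otimes U^*$ we put
\[ Z_i(R)=\{c\in S^iX\otimes U \mid R\circ c=0\}. \]

\item\label{not:elementary} A component is \emph{elementary} if its members are supported at one point. It is then birational to $H_0\times\Af^n$, where $H_0$ is the locus of members supported at the origin. The general member of any component is a disjoint union of general members of elementary components \cite[Lemma 1]{I}. Hence every component is birational to a product of symmetric powers of elementary ones.
\end{enumerate}

\section{The socle degree of a general algebra}\label{sec:socle}

We call $A$ \emph{cleavable} if it deforms to a scheme with at least two points. The general algebra of an elementary component is not cleavable.

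\begin{lemma}\label{lem:cleave}
Let $A=S/I$ be finite and let $\OO_C=S/J$ be Cohen--Macaulay of dimension one. Let $v\in\m$ satisfy $vJ\subset I$, and let $\theta$ be an element of the total quotient ring of $\OO_C$ with $\theta I\OO_C\subset\OO_C$. If $v\theta$ has a pole on some branch of $C$, then $A$ is cleavable.
\end{lemma}

\begin{proof}
Put $B=S/(I\cap J)$ and let $\iota:\mathfrak b\to B$ be the inclusion of $\mathfrak b=I/(I\cap J)\simeq I\OO_C$. For $u\in\mathfrak b$ lift $\theta u$ to $w\in S$ and set $\psi(u)=vw\in B$. This is well defined and $S$-linear because $vJ\subset I\cap J$.

The map $\iota-t\psi:\mathfrak b[[t]]\to B[[t]]$ is injective modulo $t$. So its cokernel is a finite flat $k[[t]]$-algebra with special fibre $A$. The generic fibre contains the origin, since $v\in\m$. On a branch where $v\theta$ has a pole, it also contains the point given by $t=1/(v\theta)$, which is not the origin.
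\end{proof}

Assume now that $h_3\leq2$ and $s\geq3$. The cubes of elements of $V$ span $\m^3/\m^4$. Since this space has dimension at most two, the cubing map is dominant, and its differential at a general $\xi\in V$ is surjective. By Nakayama's lemma,
\begin{equation}\label{eq:cube}
\m^3=\xi^2\m \quad\text{in } A .
\end{equation}
In particular $\m^4=\xi\m^3$, so the $k[[\xi]]$-module $\m^3$ has at most two generators. We have $\xi^s\neq0$, so $\xi^3$ generates a direct summand of maximal length $a=s-2$. A complement is cyclic, generated by some $\xi^2\eta$ with $\eta\in\m$, and has length $b\leq a$.

Multiplication by $\xi^2$ identifies the maximal ideal of $A/\ann(\xi^2)$ with $\m^3$. If $b=0$, this ring is $k[[\xi]]/(\xi^{a+1})$. If $b>0$, we can choose coordinates $\xi,\eta,\zeta_3,\dots,\zeta_n$ of $S$ with $\xi^2\zeta_i=0$ in $A$. Then $A/\ann(\xi^2)=k[[\xi,\eta]]/\mathfrak a$, where
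\begin{equation}\label{eq:a}
\mathfrak a=(\xi^{a+1},\ \xi^b\eta,\ \varrho),\qquad \varrho=\eta^2-\beta\eta-\gamma,\qquad \beta,\gamma\in\xi k[[\xi]] .
\end{equation}
From $\xi^b\varrho\in\mathfrak a$ we get $\gamma\in(\xi^{a+1-b})$. By \eqref{eq:cube} the ideal $\ann(\xi^2)$ kills $\m^3$. Therefore the leading forms of degree at least four in $M$ all lie in a polynomial ring in two variables.

\begin{theorem}\label{th:socle}
Suppose that $A$ is not cleavable, $h_3\leq2$ and $s\geq5$. Then $s=5$, and $M$ is generated by $M_{\leq2}$ and two polynomials
\[ f_1\equiv \tfrac1{120}x^5+\tfrac16x^3l,\qquad f_2\equiv\tfrac16x^3y \pmod{P_{\leq3}}, \]
where $x,y,l\in X$ and $x,y$ are linearly independent.
\end{theorem}

\begin{proof}
We have $a\geq3$. We apply Lemma \ref{lem:cleave}, using that $I$ lies in the preimage of $\ann(\xi^2)$.

If $b=0$, take for $C$ a smooth curve containing $\operatorname{Spec}A/\ann(\xi^2)$, with $v=\xi^2$ and $\theta=\xi^{-a-1}$. If $b=1$ and $\gamma\in(\xi^{a+1})$, take $J=(\eta,\zeta)$, $v=\xi^3$ and $\theta=\xi^{-a-1}$. If $b=1$ and $\gamma$ has order $a$, then $\mathfrak a=(\xi\eta,\eta^2-\gamma)$; take $J=(\xi\eta,\zeta)$, $v=\xi^2$ and $\theta=(\eta^2-\gamma)^{-1}$. If $b\geq3$, take $J=(\varrho,\zeta)$, $v=\xi^2$ and $\theta=\xi^{-3}$. In each case $v\theta$ has a pole. Hence $b=2$.

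Now take $J=(\varrho,\zeta)$, $v=\xi^2$ and $\theta=(\eta-\beta)/\xi^{a+1}$. This is allowed, because $\theta\xi^2\eta=\gamma/\xi^{a-1}$ lies in $k[[\xi]]$. Over $k((\xi))$ the element $v\theta$ has trace $-\beta/\xi^{a-1}$ and norm $-\gamma/\xi^{2a-2}$. It has no pole, so $\beta\in(\xi^{a-1})$ and $\gamma\in(\xi^{2a-2})$. The same argument with $\varrho-\xi^2\eta$ in place of $\varrho$ gives $\beta+\xi^2\in(\xi^{a-1})$. Thus $a=3$ and $\mathfrak a=(\xi^4,\xi^2\eta,\eta^2)$.

We first compute $M$ in the coordinates $\xi,\eta,\zeta_i$, with dual variables $x,y,z_i$. The module $\xi^2\circ M$ is generated by $x^3$ and $xy$. Choose $f_1,f_2\in M$ with $\xi^2\circ f_1=x^3/6$ and $\xi^2\circ f_2=xy$. By \eqref{eq:cube} they generate $M/M_{\leq2}$. Since $\zeta_i$ and $\eta^2$ kill $\m^3$, modulo $P_{\leq3}$ we have
\[ f_1\equiv\tfrac1{120}x^5+\lambda_1xy^3+\mu_1y^4,\qquad f_2\equiv\tfrac16x^3y+\lambda_2xy^3+\mu_2y^4 . \]
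The leading forms $x^3/6$ of $\xi^2\circ f_1$ and $x^2y/2+\lambda_2y^3$ of $\xi\circ f_2$ span all cubic leading forms, because $h_3\leq 2$. Applying this to $\eta\circ f_2$ and $\eta\circ f_1$ gives $\lambda_i=\mu_i=0$.

Finally we return to the original coordinates. An automorphism of $S$ which is the identity modulo $\m^2$ acts on $P$ by $f\mapsto f+\sum_i x_i(\alpha_i\circ f)+\cdots$. Here $x_i\in X$, $\alpha_i\in S^2V$, and the omitted terms have degree at most $\deg f-2$. This produces the term $x^3l$.
\end{proof}

\section{Strata of Kronecker modules are rational}\label{sec:kronecker}

We begin with an elementary fact on quotients by groups of units. Let $\Lambda$ be a finite dimensional algebra over a field $K\supset k$, and let $L$ be a finite dimensional $\Lambda$-module. Over $\overline K$, the orbit $\Lambda^\times\varphi$ of $\varphi\in L$ is open and dense in $\Lambda\varphi$. So two elements are in the same orbit if and only if they generate the same submodule. Let $\Gamma(L)$ be the image of the rational map $\varphi\mapsto\Lambda\varphi$ to a Grassmannian. It is a birational quotient of $L$ by $\Lambda^\times$.

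\begin{lemma}\label{lem:units}
$\Gamma(L)$ is rational over $K$.
\end{lemma}

\begin{proof}
We use induction on $\dim L$. Let $L'\subset L$ be a simple submodule. It stays simple over the purely transcendental field $K(L)$, so the generic $\Lambda\varphi$ either contains $L'$ or meets it trivially. In the first case $\Gamma(L)$ is birational to $\Gamma(L/L')$. In the second case, the generic fibre of $\Gamma(L)\dashrightarrow\Gamma(L/L')$ is birational to the space of splittings of an extension $0\to L'\to\widetilde N\to N\to0$. Indeed, every splitting gives a cyclic submodule of the generic dimension. These splittings form an affine space.
\end{proof}

In the rest of this section $\dim U=2$, and $\PP^1$ is the space of lines in $U$. A subspace $R\subset V\otimes U^*$ defines the Kronecker module
\[ \Kr_R=\big(V\otimes U^*\to (V\otimes U^*)/R\big). \]
By Kronecker's theorem \cite[Chapter XII]{G}, it is a direct sum of blocks of three kinds:
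\begin{itemize}
\item the modules $\big(H^0(\mathcal F)\otimes U^*\to H^0(\mathcal F(1))\big)$ for $\mathcal F=\OO_{mp}$, with $p\in\PP^1$ and $m\geq1$;
\item the same modules for $\mathcal F=\OO(j)$, with $j\geq0$;
\item the preinjective blocks, with dimension vectors $(j+1,j)$.
\end{itemize}
We denote modules of the first two kinds by their sheaves. Their homomorphisms are those of the sheaves, and they receive no nonzero map from a preinjective block. Blocks of the last two kinds are called \emph{singular}. They are determined by their dimension vectors.

\begin{defin}\label{def:standard}
We call $g\in S^4X\otimes U$ \emph{standard} if in some basis of $U$ it is one of
\[ (0,0),\qquad (x^4,0),\qquad (x^4,y^4),\qquad (x^4,x^3y), \]
with $x,y$ independent. We then also call $E=\{r\in V\otimes U^*\mid r\circ g=0\}$ standard.
\end{defin}

The following facts are read off from the four forms. The module $\Kr_E$ is the sum of blocks of dimension vector $(1,0)$ and of $\OO_D$, where $D$ is $0$, $p$, $p+p'$, $2p$ respectively. The standard $g$ with a given $E$ form an open subset of the space $Z_4(E)$, of dimension $\deg D$. The spans $T_E$ and $Q_E$ of the first and second derivatives of $g$ depend only on $E$. Explicitly, $Q_E$ is $0$, $\langle x^2\rangle$, $\langle x^2,y^2\rangle$, $\langle x^2,xy\rangle$ respectively. For $R\subset E$ we put
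\[ Z(R,E)=\{c\in S^3X\otimes U\mid R\circ c\subset Q_E\}. \]

By a \emph{rational stratum} we mean an irreducible constructible set with rational closure.

\begin{prop}\label{prop:strata}
\begin{enumerate}[i)]
\item The pairs $R\subset E$ with $E$ standard form a finite union of rational strata, on each of which $\dim Z(R,E)$ and the shape of $D$ are constant.
\item The pairs $R_0\subset R\subset V\otimes U^*$ form a finite union of rational strata, on each of which $\dim Z_2(R_0)$ and $\dim Z_3(R)$ are constant.
\end{enumerate}
\end{prop}

\begin{proof}
Given finitely many Kronecker modules, label each $p\in\PP^1$ by the sizes of their blocks at $p$. Their \emph{type} consists of the singular blocks and of the nontrivial labels, counted with multiplicity. The labelled configurations of a given type form an open subset $\mathcal B$ of a product of symmetric powers of $\PP^1$. So $\mathcal B$ is rational. The points with a given label form a reduced divisor $\Delta$, and sums of the modules $\OO_{m\Delta}$ and of singular blocks give a family over $\mathcal B$ realizing the type. Put $K=k(\mathcal B)$.

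The decomposition of $V$ into blocks splits $Z_2(R)$ and $Z_3(R)$ into multihomogeneous pieces. Each piece involves at most three blocks. The group $\GL(U)$ preserves the singular blocks and is triply transitive on $\PP^1$. Hence the dimension of each piece depends only on the type.

\medskip
\emph{ii)} Fix the type of $(\Kr_{R_0},\Kr_R)$, and let $(\Kr_0,\Kr)$ be the family over $\mathcal B$. A pair of this type comes from an identification of the source space of $\Kr_0$ with $V$, together with a homomorphism $\Kr_0\to\Kr$ that is bijective on source spaces. As $\dim\Hom(\Kr_0,\Kr)$ is constant, these pairs form an irreducible set.

Over $K$, the possible $R_0$ form an orbit $\GL(V)/\Lambda^\times$ with $\Lambda=\End(\Kr_0)$. It is rational by Lemma \ref{lem:units}, applied to the right module $\End(V)$. Given $R_0$, the possible $R$ form a birational quotient of $\Hom(\Kr_{R_0},\Kr)$ by $\End(\Kr)^\times$, and the lemma applies again.

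\medskip
\emph{i)} To give $E\supset R$ is to give $D$ and a surjection $\varphi:\Kr_R\to\OO_D$, up to automorphisms of $\OO_D$. For each block $N$ of $\Kr_R$ put
\[ \Phi(N)=\varphi\circ\Hom(N,\Kr_R)\subset\Hom(N,\OO_D). \]
If $\varphi$ and $\varphi'$ give the same spaces $\Phi(N)$, then each factors through the other. They generate the same $\End(\Kr_R)$-module, and so they differ by an automorphism of $\Kr_R$.

If $N$ is preinjective or supported outside $D$, then $\Phi(N)=0$. If $N=\OO_{mp}$, then $\Phi(N)$ is a submodule of a cyclic $\OO_{mp}$-module and is determined by its dimension. If $N=\OO(j)$, then $\Hom(N,\OO_D)\simeq\OO_D$ has dimension at most two. So $\Phi(N)$ is either the ideal of a subdivisor of $D$, or a line spanned by a unit when $\deg D=2$. The latter happens for at most one $j$, since it forces $\Phi(\OO(i))$ to be everything for $i<j$. Moreover the automorphisms of $\OO_D$ act transitively on such lines.

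We refine the type of $\Kr_R$ by recording this exceptional $j$, and by adding to the label of $p$ its multiplicity in $D$, its multiplicities in the subdivisors, and the numbers $\dim\Phi(\OO_{mp})$. There are finitely many refined types. Fix one that occurs, and let $\mathcal B$ and $K$ now refer to it. By the above, the pairs over a point of $\mathcal B$ form one $\GL(V)$-orbit.

Locally on $\mathcal B$ we can prescribe all the spaces $\Phi(N)$. The surjections $\varphi$ realizing them are open in a linear space. By transitivity of $\GL(U)$ on the divisors $D$ of a given shape, this open set is always nonempty and has constant dimension. Hence the pairs of our type form an irreducible set, whose generic fibre over $\mathcal B$ has a $K$-point $(R,E)$. That fibre is $\GL(V)/\Lambda^\times$, where $\Lambda\subset\End(V)$ is the algebra preserving $R$ and $E$. It is rational by Lemma \ref{lem:units}.

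It remains to consider $\dim Z(R,E)$. Write $V=V'\oplus V_1\oplus\dots\oplus V_r$, where the $V_i$ are the blocks supported at points outside $D$, and decompose $X$ dually. Then $Q_E\subset S^2X'$, and $Z(R,E)$ is multihomogeneous. Its pieces in $S^3X'\otimes U$ and in $(S^2X'\cdot X_i)\otimes U$ involve the points of $D$ and at most one more point. So their dimensions are constant, again by triple transitivity. The other pieces are pieces of $Z_3(R)$.
\end{proof}

\section{Components with $h_3\leq2$ are rational}\label{sec:rational}

\begin{theorem}\label{th:rational}
Let $H$ be an irreducible component of $\hilb^n_d$ whose general member has $h_3\leq2$ at every point. Then $H$ is rational.
\end{theorem}

\begin{proof}
Symmetric powers of rational varieties are rational \cite{M}. By Notation \ref{not:elementary} we may therefore assume that $H$ is elementary. The subschemes of $\Af^n$ that are embedded by a fixed projection to $\Af^e$ form an open set, which is a vector bundle over the Hilbert scheme of $\Af^e$. So we may also assume that the general member has $h_1=n$. By \cite{F} we may assume $n\geq3$. It is then enough to prove that $H_0\times\Af^3$ is rational.

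Let $M$ be the inverse system of a general member of $H_0$. Let $f_1,\dots,f_u\in M$ give minimal generators of $M/M_{\leq2}$. Then $u$ is the dimension of the socle of $\m^3$. As $\m^3$ is a sum of at most two cyclic $k[[\xi]]$-modules, $u\leq2$. We divide the proof into four steps.

\medskip
\textbf{Step 1.} \emph{The terms of degree two.} If $\sum\alpha_i\circ f_i$ has degree at most two, then all $\alpha_i$ lie in $\m$. Hence the space $Q_{\min}$ of quadratic parts of such sums depends only on the $f_i$ modulo $P_{\leq2}$. Fix these classes. Then $M$ is given by an arbitrary subspace $Q\supset Q_{\min}$ of dimension $h_2$, and by arbitrary quadratic parts of the $f_i$, taken modulo $Q$. If $\dim Q_{\min}$ is constant in a family, these choices form an affine bundle over a Grassmann bundle, both Zariski locally trivial. This settles the case $u=0$.

In each remaining case we add auxiliary data to $M$. This gives a variety $\widetilde H$ birational to $H_0\times\Af^r$, with $r\leq3$. We then cover a dense subset of $\widetilde H$ by finitely many irreducible rational families, each parameterizing injectively inverse systems of length $d$ with such data. One of these families contains a dense subset of $\widetilde H$. Since $H$ is a component, all members of that family belong to $H$. So the family is birational to $\widetilde H$, and $H$ is rational.

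\medskip
\textbf{Step 2.} \emph{The case $s\leq4$, $u=1$.} Here $\widetilde H=H_0$. Write $f_1\equiv g+c$ modulo $P_{\leq2}$, with $g$ a quartic, possibly zero, and $c$ a cubic. Let $T_g$, $Q_g$, $X_g$ be the spans of the first, second and third derivatives of $g$. Then $\dim X_g=\dim T_g\leq2$. The pair $(g,\ c \bmod T_g)$ is determined by $M$ up to a scalar.

The quartics with given $\dim X_g$ and $\dim Q_g$ form a rational variety. Indeed they are zero, or fourth powers, or general binary quartics, or binary quartics with vanishing catalecticant. The last condition is irreducible and linear in one coefficient.

Put $R=\{v\in X_g^\perp\mid v\circ c\in Q_g\}$. Then $Q_{\min}=Q_g+X_g^\perp\circ c$ has dimension $\dim Q_g+\dim X_g^\perp-\dim R$. Given $g$, the subspace $R$ ranges over a Grassmannian. Given $R$, the cubic $c$ ranges over an open subset of $S^3(R^\perp)+X\cdot Q_g$, which has constant dimension. Dividing by $T_g$ and by scalars, and using Step 1, we get the required families.

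\medskip
\textbf{Step 3.} \emph{The case $s\leq4$, $u=2$.} The auxiliary datum is an isomorphism $U^*\to M/(\m\circ M+M_{\leq2})$, up to a scalar. Thus $r=3$. Lift it to $f\in P\otimes U$, and let $g$ and $c$ be the quartic and cubic parts of $f$.

We claim that $g$ is standard. This is clear if $h_4=0$. If $h_4=1$, then $g=(g_1,0)$ in a suitable basis. The cubic $c_2$ is not a derivative of $g_1$, so $g_1$ has only one derivative up to scalars, and is a fourth power. If $h_4=2$, then by \S\ \ref{sec:socle} the components of $g$ span a pencil of binary quartics, with a two-dimensional space of derivatives. The two binary cubics annihilating this pencil generate at most three independent quartics, so they have a common quadratic factor. The pencil is the space of quartics killed by that factor, namely $\langle x^4,y^4\rangle$ or $\langle x^4,x^3y\rangle$.

Let $E$ be as in Definition \ref{def:standard}, and put $R=\{r\in E\mid r\circ c\in Q_E\}$. A point of $\widetilde H$ determines $(g,\ c\bmod T_E\otimes U)$ up to a scalar. Moreover
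\[ Q_{\min}=Q_E+E\circ c,\qquad \dim Q_{\min}=\dim Q_E+\dim E-\dim R . \]
Let $(R,E)$ range over a stratum of Proposition \ref{prop:strata} \emph{i)}. Then $(g,c)$ ranges over an open subset of the projectivization of the vector bundle with fibre
\[ Z_4(E)\oplus Z(R,E)/(T_E\otimes U). \]
With Step 1 this gives the required families.

\medskip
\textbf{Step 4.} \emph{The case $s\geq5$.} We use Theorem \ref{th:socle}. The leading forms of $M$ in degree four span $\langle x^4,x^3y\rangle$, and those in degree three span $\langle x^3,x^2y\rangle$. Fix a general $\xi\in V$ and put $X'=\xi^\perp\subset X$. We normalize $\xi\circ x=1$. Subtracting multiples of $\xi\circ f_1$ from $f_1$ and $f_2$, we may assume $y,l\in X'$. Now $M$ determines $x$, determines $y$ up to a scalar, and determines $l$ up to a multiple of $y$. The auxiliary datum is a choice of $(y,l)$, so $r=2$.

Modulo $P_{\leq2}$ write
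\[ f_1\equiv\tfrac1{120}x^5+\tfrac16x^3l+\tfrac12xl^2+c_1,\qquad f_2\equiv\tfrac16x^3y+xyl+c_2 . \]
The cubics $c_i$ are determined modulo $\langle x^3,x^2y\rangle$. Let $\alpha,\beta\in\m$ have linear parts $\alpha_1,\beta_1$. Let $\alpha_2$ be the quadratic part of $\alpha$, and put $\rho=\alpha_2\circ(x^2/2)$. Then $\alpha\circ f_1+\beta\circ f_2$ has degree at most two if and only if
\[ \alpha_1\circ x=\beta_1\circ x=0,\qquad \rho+\alpha_1\circ l+\beta_1\circ y=0 . \]
Modulo $\langle x^2,xy\rangle$, its quadratic part is then
\[ (\rho+\alpha_1\circ l+\beta_1\circ y)\,xl+\alpha_1\circ c_1+\beta_1\circ c_2=\alpha_1\circ c_1+\beta_1\circ c_2 . \]
So $Q_{\min}=\langle x^2,xy\rangle+(V'\otimes U^*)\circ c$, where $U=k^2$, $c=(c_1,c_2)$ and $V'=x^\perp\simeq X'^*$.

Write $c=c'+xc''+x^2c'''$ with $c'\in S^3X'\otimes U$, $c''\in S^2X'\otimes U$ and $c'''\in (X'/\langle y\rangle)\otimes U$. Put
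\[ R=\{r\in V'\otimes U^*\mid r\circ c'=0,\ r\circ c''\in\langle y\rangle\},\qquad R_0=\{r\in R\mid r\circ c''=0\}. \]
Then $\dim Q_{\min}=2n-\dim R$ and $\dim R/R_0\leq1$.

We now choose the data in the following order. First, $x$ and $l$ range over affine spaces, and $(R_0,R)$ ranges over a stratum of Proposition \ref{prop:strata} \emph{ii)} for $V'$. Next, $(c',c'')$ ranges over $Z_3(R)\oplus Z_2(R_0)$. Then $y$ ranges over $X'$ if $R_0=R$, and over the line $R\circ c''$ otherwise. Finally $c'''$ is arbitrary. All other requirements are open conditions. With Step 1 we again obtain the required families.
\end{proof}

\section{Components with $h_3=3$ and line arrangements}\label{sec:lines}

In this section $\dim U=3$. Let $\ell_1,\dots,\ell_N\in U^*$ define distinct lines in $\PP^2$, not all through one point. Put $U_i=\ker\ell_i$, and let $p_{ij}=p_{ji}$ span $U_i\cap U_j$. For fixed $i$, the vectors $p_{ij}$ span $U_i$.

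The \emph{realization scheme} $\mathcal R$ parameterizes $N$-tuples of distinct lines for which the same $3\times3$ determinants vanish and the others are invertible. We use Mn\"ev's theorem in the following form (\cite[Th\'eor\`eme I.14]{L}; see also \cite{LV}). \emph{For every affine scheme $Y$ of finite type over $\mathbb Z$, there is a realization scheme $\mathcal R$ on which $\PGL_3$ acts freely, such that $\mathcal R/\PGL_3$ is isomorphic to an open subset of some $Y\times\Af^r$ that surjects onto $Y$.}

Choose disjoint finite sets $\Omega_1,\dots,\Omega_N$ with $|\Omega_i|=e+i$ and $e\gg0$, and let $\Omega$ be their union. Let $X$ have the basis $x_{a\omega}$, for $a\in\{1,2,3\}$ and $\omega\in\Omega$, and let $\partial_{a\omega}$ be the dual basis of $V$. Grouping by $\omega\in\Omega_i$ gives $V=\bigoplus V_i$, and grouping by $a$ gives $V=V^1\oplus V^2\oplus V^3$. We use the same indices for $X$. For a nonempty $J\subset\{1,2,3\}$ put $V^J=\bigoplus_{a\in J}V^a$ and $V_i^J=V_i\cap V^J$. Finally put
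\[ q_{ab}=\sum_{\omega}x_{a\omega}x_{b\omega},\qquad Q_1=\langle q_{ab}\rangle,\qquad Q_1^J=\langle q_{ab}\mid a,b\notin J\rangle . \]

Let $R=\bigoplus_i V_i\otimes\ell_i$. Then $\overline V=(V\otimes U^*)/R=\bigoplus_i V_i\otimes U_i^*$ has dimension $2n$. An element $F\in S^3X\otimes U$ lies in $Z_3(R)$ if and only if the coefficient of each monomial in $X_iX_jX_l$ lies in $U_i\cap U_j\cap U_l$. For such an $F$ we put
\[ Q=\overline V\circ F+Q_1\subset S^2X . \]

\begin{defin}
A linear map $\nu$ from a subspace $V'\subset V$ to $S^2X$ is \emph{closed} if $t\circ\nu(s)=s\circ\nu(t)$ for all $s,t\in V'$.
\end{defin}

For example, $s\mapsto s\circ G$ is closed for every cubic $G$. We identify a quadric $q$ with the bilinear form $q(s,t)=st\circ q$.

\begin{lemma}\label{lem:sigma}
A general linear map $\sigma_i:\bigoplus_{j\neq i}V_j\to S^2X_i$ has the following properties, for all $a$, $J$ and $j\neq i$.
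\begin{enumerate}[i)]
\item If $q\in Q_1$ and $\sigma_i(v)+q$ vanishes on $V_i^a$, then $v=0$.
\item If $s\mapsto\sigma_i(v(s))+q(s)|_{V_i}$ is closed on $V_i^J$, with $v$ and $q$ linear and $q(s)\in Q_1$, then $v=0$ and $q(s)\in Q_1^J$.
\item If $\alpha:V_i^J\to V_i$ is linear and $\sigma_i(v)(\alpha s,t)$ is symmetric in $s,t$ for all $v\in V_j$, then $\alpha$ is a scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
Each property is an open condition, so one example for each is enough.

\emph{i)} and \emph{ii)}. Take $a\in J$. Choose distinct $\omega_1,\dots,\omega_r,\omega'_1,\dots,\omega'_r\in\Omega_i$ with $\binom r2\geq n$, leaving at least two elements of $\Omega_i$ unused. This is possible for $e\gg0$. Let $\sigma_i$ be injective with values in the span of the quadrics $x_{a\omega_\kappa}x_{a\omega'_\lambda}-x_{a\omega_\lambda}x_{a\omega'_\kappa}$. Then \emph{i)} is clear.

For \emph{ii)}, let $s=\partial_{b\omega}$ and $t=\partial_{b'\omega'}$, where $b,b'\in J$ and $\omega'\neq\omega$ is unused. Comparing coefficients of $x_{c\omega'}$ in the closedness condition shows that $q_{b'c}$ does not occur in $q(s)$. So $q(s)\in Q_1^J$, and $s\mapsto\sigma_i(v(s))$ is itself closed. Now $\sigma_i(v(\partial_{a\omega_\iota}))(\partial_{a\omega_\kappa},\partial_{a\omega'_\lambda})$ is symmetric in $\iota,\kappa$ and alternating in $\kappa,\lambda$, hence zero. Thus $v(\partial_{a\omega_\iota})=0$. By closedness every $\sigma_i(v(s))$ is killed by all the $\partial_{a\omega_\iota}$, so it is zero.

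\emph{iii)}. Let $z_\kappa$ be coordinates on $V'=V_i^J$. An endomorphism that is self-adjoint for $\sum z_\kappa^2$, $\sum\kappa z_\kappa^2$ and $(\sum z_\kappa)^2$ is a scalar. So if $\sigma_i(V_j)$ contains the pullbacks of these forms under a retraction $\pi:V_i\to V'$, then $\pi\alpha$ is a scalar.

Write $V_i=V'\oplus V''$, with projection $\pi_0$ to $V'$. As $\dim V''\leq2\dim V'$, there are $\beta_1,\beta_2:V_i\to V'$ with common kernel $V'$. Let $\delta\in\End(V')$ be non-scalar, and use the five retractions $\pi_0$, $\pi_0+\beta_\kappa$, $\pi_0+\delta\beta_\kappa$. Both $\beta_\kappa\alpha$ and $\delta\beta_\kappa\alpha$ are scalars, so $\beta_\kappa\alpha=0$. Hence $\alpha=\pi_0\alpha$ is a scalar.
\end{proof}

\begin{prop}\label{prop:closed}
A general $F\in Z_3(R)$ has the following properties.
\begin{enumerate}[i)]
\item If $\epsilon\in\overline V$, $q\in Q_1$ and $\epsilon\circ F+q$ vanishes on some $V^a$, then $\epsilon=0$. In particular $\dim Q=2n+6$.
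\item Every closed $\nu:V_i\to Q$ has the form $\nu(s)=(s\otimes m+\tau(s)\otimes\ell_i)\circ F$, with $m\in U^*$ and $\tau:V_i\to V$ linear.
\item Every closed $\nu:V^J\to Q$ has the form $\nu(s)=(s\otimes m)\circ F+q(s)$, with $m\in U^*$ and $q(s)\in Q_1^J$.
\end{enumerate}
\end{prop}

\begin{proof}
We regard $\nu$ as a map to $\overline V\oplus Q_1$. The maps listed in \emph{ii)} and \emph{iii)} are closed for every $F\in Z_3(R)$, so all three properties are open conditions. We check them for
\[ F=\sum_{i\neq j}F_{ij}\otimes p_{ij}, \]
where $F_{ij}\in S^2X_i\cdot X_j$ is defined by $v\circ F_{ij}=\sigma_i(v)$ for $v\in V_j$, with $\sigma_i$ as in Lemma \ref{lem:sigma}.

An element $\epsilon\in\overline V$ is a collection of linear maps $\epsilon_j:U_j\to V_j$, and
\begin{equation}\label{eq:restrict}
(\epsilon\circ F)|_{V_i}=\sigma_i\Big(\sum_{j\neq i}\epsilon_j(p_{ij})\Big).
\end{equation}
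In the situation of \emph{i)}, Lemma \ref{lem:sigma} \emph{i)} gives $\epsilon_j(p_{ij})=0$ for all $i\neq j$. So $\epsilon=0$.

Let $\nu(s)=\epsilon(s)\circ F+q(s)$ be closed on $V_i^J$. By \eqref{eq:restrict} and Lemma \ref{lem:sigma} \emph{ii)}, we have $q(s)\in Q_1^J$ and $\epsilon_j(s)(p_{ij})=0$ for $j\neq i$. Hence $\epsilon_j(s)=\tau_j(s)\otimes\ell_i$ with $\tau_j(s)\in V_j$. For $t\in V_i^J$ and $v\in V_j$ we now have
\[ \nu(s)(t,v)=\sigma_i(v)\big(\epsilon_i(s)(p_{ij}),t\big). \]
By Lemma \ref{lem:sigma} \emph{iii)}, each map $s\mapsto\epsilon_i(s)(p_{ij})$ is a scalar. As the $p_{ij}$ span $U_i$, we get $\epsilon_i(s)=s\otimes m_i$ with $m_i\in U_i^*$. For $J=\{1,2,3\}$ this is \emph{ii)}.

Now let $\nu$ be closed on $V^J$. The description above holds on each $V_i^J$. For $s\in V_i^J$ and $t\in V_j^J$ with $j\neq i$, the component in $X_j$ of $t\circ\nu(s)-s\circ\nu(t)$ is $t\circ\sigma_j(w)$, where
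\[ w=\big(m_i(p_{ij})-m_j(p_{ij})\big)s+\sum_{l\neq i,j}\ell_i(p_{jl})\,\tau_l(s). \]
So $w=0$ by Lemma \ref{lem:sigma} \emph{i)}. Given $i\neq l$, we can choose $j$ such that the three lines are not concurrent, and we find $\tau_l(s)=0$. We also find $m_i(p_{ij})=m_j(p_{ij})$ for all $i\neq j$.

Choose three of the lines forming a triangle. The values at its vertices define $m\in U^*$, which restricts to $m_i$ on each side. Any other line meets the triangle in at least two points. So $m$ restricts to $m_i$ for every $i$, and this proves \emph{iii)}.
\end{proof}

Fix a general $F$, and let $A=S/I$ be the graded algebra with inverse system
\[ M=P_{\leq1}\oplus Q\oplus (U^*\circ F). \]
By Proposition \ref{prop:closed} \emph{i)}, for $m\neq0$ the cubic $m\circ F$ has more than three independent derivatives. In particular $A$ has Hilbert function $(1,n,2n+6,3)$.

\begin{prop}\label{prop:negative}
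The ideal $I$ is generated by quadrics, and the elements of negative degree of $\Hom(I,A)$ are the infinitesimal translations.
\end{prop}

\begin{proof}
A cubic killed by $I_2=Q^\perp$ has all its derivatives in $Q$, so it lies in $U^*\circ F$ by Proposition \ref{prop:closed} \emph{iii)}. A quartic killed by $I_2$ therefore has all its derivatives in $U^*\circ F$. It then depends on at most three variables, while no nonzero $m\circ F$ does. So it is zero, and $I=(I_2)$.

Let $\varphi\in\Hom(I,A)$ have degree $-1$. It is determined by a map $I_2\to V$, whose coordinates are elements $\mu_{a\omega}\in I_2^*=S^2X/Q$. The translation by $l\in X$ has $\mu_{a\omega}=lx_{a\omega}$.

Pair $\varphi:I_3\to A_2$ with $q_{ab}$ for $a\neq b$, or with $q_{aa}/2$, and extend the resulting functional to $S^3V$. We get cubics $G_{ab}=G_{ba}$. The linearity of $\varphi$ gives, modulo $Q$,
\[ \partial_{b\omega}\circ G_{ab}\equiv\mu_{a\omega},\qquad \partial_{c\omega}\circ G_{ab}\equiv0\quad(c\neq a,b). \]
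Apply Proposition \ref{prop:closed} \emph{iii)} to the second congruence. After subtracting elements of $U^*\circ F$ we have
\[ G_{aa}=C_a+\tfrac12l_aq_{aa},\qquad G_{12}=C_{12}+\lambda_{11}q_{11}+\lambda_{12}q_{12}+\lambda_{22}q_{22}. \]
Here $C_a\in S^3X^a$, $l_a\in\bigoplus_{c\neq a}X^c$, $C_{12}\in S^3(X^1\oplus X^2)$ and $\lambda_{ab}\in X^3$. We take the representatives $\mu_{a\omega}=\partial_{a\omega}\circ C_a+l_ax_{a\omega}$. The two differences below lie in $Q$ and vanish on $V^3$. By Proposition \ref{prop:closed} \emph{i)},
\begin{equation}\label{eq:Q1}
\partial_{2\omega}\circ G_{12}-\mu_{1\omega}\in Q_1,\qquad \partial_{1\omega}\circ G_{12}-\mu_{2\omega}\in Q_1 .
\end{equation}
No nonzero element of $Q_1$ is a product of linear forms. So the components of \eqref{eq:Q1} in $X^1X^3$ and $X^2X^3$ show that $l_1$ and $l_2$ both have component $\lambda_{12}$ in $X^3$. By symmetry, there is $l\in X$ with $l-l_a\in X^a$ for all $a$.

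Subtract the translation by $l$ from $\varphi$, and $lq_{12}$ from $G_{12}$. Then $\mu_{a\omega}\in S^2X^a$, and \eqref{eq:Q1} still holds. Let $G'$ be the component of $G_{12}$ in $S^2X^1\cdot X^2$. The second relation gives $\partial_{1\omega}\circ G'=c_\omega q_{12}$ with $c_\omega\in k$. Differentiating again gives $c_\omega x_{2\omega'}=c_{\omega'}x_{2\omega}$, so $G'=0$. The first relation now gives $\mu_{1\omega}\in Q_1$. By symmetry $\varphi=0$.

An element $\varphi$ of degree $-2$ is given by some $\mu\in S^2X/Q$. Its product with $\partial_{1\omega}$ has one coordinate equal to $\mu$ and the others zero. By the above, this product is the translation by some $l$. For $\omega'\neq\omega$ the quadric $lx_{1\omega'}$ lies in $Q$ and vanishes on $V^3$, so it lies in $Q_1$. Hence $l=0$ and $\mu=0$. There is nothing in lower degrees, as $I=(I_2)$.
\end{proof}

\begin{theorem}\label{th:universal}
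Every irreducible variety $Y$ defined over $\overline{\mathbb Q}$ is stably birational, for some $n$, to a generically smooth elementary component of $\hilb^n_{3n+10}$ whose general member has Hilbert function $(1,n,2n+6,3)$.
\end{theorem}

\begin{proof}
A smooth affine open subset of $Y$ is a connected component of the base change of an affine scheme of finite type over $\mathbb Z$. Apply Mn\"ev's theorem to that scheme. An arrangement with trivial stabilizer contains four lines in general position, so $\mathcal R\to\mathcal R/\PGL_3$ is a trivial bundle. Thus $\mathcal R$ has, over $k$, a smooth irreducible invariant open subset $\mathcal R^\circ$ which is stably birational to $Y$. We use the construction above for an arrangement in $\mathcal R^\circ$.

Let $\mathcal T$ parameterize the following data:
\begin{itemize}
\item an arrangement in $\mathcal R^\circ$, and a decomposition $V=\bigoplus V_i$ with $\dim V_i=3(e+i)$;
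\item an element $F\in Z_3(R)$ with $\dim(\overline V\circ F)=2n$;
\item a space of quadrics $Q\supset\overline V\circ F$ of dimension $2n+6$;
\item an element $q\in(S^2X/Q)\otimes U$, and a point of $\Af^n$.
\end{itemize}
The dimension of $Z_3(R)$ is constant on $\mathcal R^\circ$. So $\mathcal T$ is smooth, irreducible and stably birational to $Y$. The inverse system $P_{\leq1}+Q+U^*\circ(F+q)$, placed at the chosen point, defines a morphism $\pi:\mathcal T\to\hilb^n_{3n+10}$.

We claim that $d\pi$ maps onto $\Hom(I,A)$ at the graded algebra $A$ constructed above. In negative degrees this is Proposition \ref{prop:negative}. As $I=(I_2)$, the part of positive degree embeds in $\Hom(I_2,A_3)=(S^2X/Q)\otimes U$, and it is obtained by varying $q$.

A tangent vector of degree zero is a graded first order deformation $(Q_\varepsilon,F+\varepsilon F')$ of $M$. For $r\in R$ we have $\varepsilon\,(r\circ F')\in Q_\varepsilon$, so $r\circ F'\in Q$. Apply Proposition \ref{prop:closed} \emph{ii)} to the closed map $s\mapsto(s\otimes\ell_i)\circ F'$ on $V_i$. We get $m_i$ and $\tau_i$ such that
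\[ \big((s-\varepsilon\tau_i(s))\otimes(\ell_i-\varepsilon m_i)\big)\circ(F+\varepsilon F')=0\qquad (s\in V_i). \]
This gives deformations of the decomposition and of the lines. Suppose that the lines $i,j,l$ are concurrent. In coordinates adapted to the deformed decomposition, take the coefficient in $F+\varepsilon F'$ of a monomial in $X_iX_jX_l$. It is nonzero modulo $\varepsilon$ because $F$ is general, and it is killed by the three deformed linear forms. So their determinant vanishes, and the deformed lines are a tangent vector to $\mathcal R^\circ$. Our deformation therefore comes from $\mathcal T$, and the claim follows.

Since $\mathcal T$ is smooth, the claim implies that the Hilbert scheme is smooth at $A$ and that $\pi$ dominates the component $H$ through $A$. This component is elementary and has the stated Hilbert function.

Finally, a member of $\pi(\mathcal T)$ together with an isomorphism $U^*\to M/M_{\leq2}$ comes from exactly one point of $\mathcal T$. Indeed it determines $F$, $Q$, $q$ and the support, and $R$ is the kernel of $r\mapsto r\circ F$. The spaces $V_i\otimes\ell_i$ are the only nonzero spaces of the form $R\cap(V\otimes\ell)$, and they are ordered by dimension. Hence $\mathcal T$ is birational to $H\times\GL_3$, and $H$ is stably birational to $Y$.
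\end{proof}

\end{document}
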